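\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\nrd}{nrd}

\begin{document}

\title[Rational Points on Quartic del Pezzo Surfaces]
{Almost Linear Lower Bounds for Rational Points on Quartic del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth quartic del Pezzo surface over $\QQ$ with a
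rational point has $\gg B^{1-\ep}$ rational points of height at most
$B$, outside any thin set and inside any adelic open set allowed by the
Brauer--Manin obstruction. No conic bundle is required, so that
surfaces of Picard rank one are included.
\end{abstract}

\maketitle

\section{Introduction}

Manin's conjecture for the Ch\^atelet surfaces $x^2-ay^2=F(u,v)$ was
completed for $a=-1$ by de la Bret\`eche and Tenenbaum \cite{dlBT}, and
in general by Woo \cite{Woo}. Heath-Brown \cite{HB} showed how the
points being counted may be confined to prescribed regions. The closest
relatives of these surfaces are the quartic del Pezzo surfaces, that is,
the smooth intersections $X\subset\PP^4$ of two quadrics. Let $H$ be the
usual height on $\PP^4(\QQ)$, and let $N(B)$ be the number of rational
points of $X$ which have $H(x)\le B$ and lie on none of the 16 lines. If
$X(\QQ)\ne\emptyset$ one expects \cite{BM} that
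\[N(B)\sim c_XB(\log B)^{\operatorname{rk}\operatorname{Pic}X-1},
\qquad c_X>0.\]
When $X$ contains a conic over $\QQ$, Browning and Sofos \cite{BS}
obtained upper and lower bounds of this order, building on work of Frei,
Loughran and Sofos \cite{FLS}. For one such surface the asymptotic
formula is due to de la Bret\`eche and Browning \cite{dlBB}.

All of this work counts points along the fibres of a conic bundle, and a
typical quartic del Pezzo surface has no such fibration. Of the 197
possible Galois actions on the lines only 73 provide one
\cite[\S1]{FLS}. For general $X$, Salberger \cite{Sal} proved that
$N(B)\ll B^{3/2+\ep}$, and Glas and Hochfilzer \cite{GH} reduced the
exponent to $5/4$ under a hypothesis on ranks of elliptic curves. In the
other direction, if $X$ has Picard rank one then every curve on it has
degree divisible by 4, and so contributes only $O(B^{1/2})$ points. We
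know of no lower bound in the literature for these surfaces which goes
beyond what such curves supply. Our aim is to reach the conjectured
exponent in every case.

\begin{theorem}\label{th1}
Let $X$ be a smooth quartic del Pezzo surface over $\QQ$ with
$X(\QQ)\ne\emptyset$, and let $\ep>0$. Then
\[N(B)\gg_{X,\ep}B^{1-\ep}\]
for all sufficiently large $B$.
\end{theorem}

This is the lower bound half of the Batyrev--Manin prediction
$N(B)=B^{1+o(1)}$. We do not prove an upper bound, or an asymptotic
formula. We can however control the location of the points, at all
places.

\begin{theorem}\label{th2}
Let $X$ and $\ep$ be as above. Let $Z\subset X(\QQ)$ be a thin set, and
let $\Omega\subseteq X(\Ad_\QQ)$ be an open set which meets the
Brauer--Manin set $X(\Ad_\QQ)^{\mathrm{Br}}$. Then, for all sufficiently
large $B$,
\[\#\{x\in X(\QQ)\cap\Omega:\,x\notin Z,\ H(x)\le B\}
\gg_{X,\Omega,Z,\ep}B^{1-\ep}.\]
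\end{theorem}

The condition on $\Omega$ is of course necessary. Salberger and
Skorobogatov \cite{SS} proved that if $X(\QQ)\ne\emptyset$ then $X(\QQ)$
is dense in $X(\Ad_\QQ)^{\mathrm{Br}}$. Since
$\operatorname{Br}X/\operatorname{Br}\QQ$ is finite, membership of the
latter set depends on only finitely many places. Moreover, given any
finite set of places, there is a finite set $S'$ disjoint from it such
that a given thin set is not dense in $\prod_{p\in S'}X(\QQ_p)$; see
Serre \cite[Theorem 3.5.3]{Serre}. We may therefore shrink $\Omega$ so
that it avoids $Z$ and the lines, and still contains a rational point.
Thus Theorems \ref{th1} and \ref{th2} are consequences of the following
statement.

\begin{theorem}\label{th3}
There is an absolute constant $A$ with the following property. Let
$x_0\in X(\QQ)$ lie on none of the lines, let $\Omega$ be a
neighbourhood of $x_0$ in $X(\Ad_\QQ)$, and let $n\ge7$. Then, for all
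sufficiently large $B$,
\[\#\{x\in X(\QQ)\cap\Omega:\,H(x)\le B\}\gg_{X,\Omega,n}B^{1-A/n}.\]
\end{theorem}

The parameter $n$ is the degree of a family of number fields. Blowing up
$x_0$ produces a cubic surface with a conic bundle, but the rational
fibres are of little use, since most points of $X$ of height $B$ lie on
fibres which are far too large to be counted. We use instead the fibres
above roots of polynomials $q$ of degree $n$, with coefficients of size
$P$. There are roughly $P^n$ such polynomials. For each of them the
field $K=\QQ[t]/(q)$ has an Arakelov class group of volume roughly $P^n$,
and the geometry of numbers gives a $K$-point on the fibre for most
classes. An explicit determinant turns this $K$-point into a rational
point of $X$, of height roughly $P^{2n}$. Finally we show that few
$K$-points can lead to the same rational point. In each of these
statements ``roughly'' hides a power of $P$ whose exponent is
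independent of $n$, and such losses become negligible when $n$ is large.

The passage from zero-cycles on a conic bundle to rational points goes
back to Colliot-Th\'el\`ene and Coray \cite{CTC}, and underlies the
qualitative theorem in \cite{SS}. The isometries in Lemma \ref{frame}
are a form of Wall's parametrization of the orthogonal group
\cite{Wall}. As in \cite{HB}, the averaging that we need is supplied by
small primes of degree one. Here they drive a random walk on the
Arakelov class group, which we control in Lemma \ref{round} by a variant
of the drift functions of Eskin, Margulis and Mozes \cite{EMM,EM}. Walks
on this group have been used for other purposes by de Boer, Ducas,
Pellet-Mary and Wesolowski \cite{BDPW}. Lemma \ref{sieve} is Ekedahl's
sieve \cite{Ek}, made uniform in the coefficients in the manner of
Browning and Heath-Brown \cite{BHB}.

\section{Proof of Theorem \ref{th3}: the construction}\label{s2}

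Let $X$ be given by $Q_0=Q_\infty=0$, with $Q_\infty$ non-singular. Put
$Q_t=tQ_\infty+Q_0$ and
\[\la y,z\ra_t=y^TG_tz=Q_t(y+z)-Q_t(y)-Q_t(z).\]
Then $f(t)=\det G_t$ is a separable quintic. A rational change of
coordinates alters heights by a bounded factor, so we may assume that
$x_0=(1,0,0,0,0)$ and
\begin{equation}\label{shape}
Q_t(y)=y_0(ty_3-y_4)+Q_t^*(y_1,y_2,y_3,y_4),
\end{equation}
with integer coefficients. Since $x_0$ lies on no line, the blow-up of
$X$ at $x_0$ is the smooth cubic surface
\[Y:\ y_4Q_\infty^*+y_3Q_0^*=0.\]
It has a conic bundle $t=y_4/y_3=-Q_0^*/Q_\infty^*$, with fibres given by
the forms
\[C_t(y_1,y_2,y_3)=Q_t(0,y_1,y_2,y_3,ty_3),\]
whose determinant is $-f(t)$. For a point $x$ of $X$ we write
$V_x=x^\perp/x$, which is a ternary quadratic space over the field of
rational functions in $t$. We identify $V_{x_0}$ with $C_t$. Given an
element $\tau$ of a ring $R$, we write $\mathcal C(R)$ for the set of
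vectors $u=(0,y_1,y_2,y_3,\tau y_3)\in R^5$ with $Q_\tau(u)=0$.

In this section $k$ is a field of characteristic zero, or of odd
characteristic in which $X$ and $Y$ remain smooth. A \emph{frame} over
$k$ consists of a $5\times n$ matrix $U$ and an $n\times(n+1)$ matrix $M$
over $k$, and a non-singular $n\times n$ matrix $T$ of polynomials in $t$
of degree at most 1. Writing $W=(U\mid x_0)$, we require that
\begin{equation}\label{fr1}
Q_t(W\xi)=M\xi\cdot T\lambda\qquad\text{for all }
\xi=(\lambda,\mu)\in k^n\times k.
\end{equation}
Polarizing, we have
\begin{equation}\label{fr2}
\la W\xi,W\xi'\ra_t=M\xi\cdot T\lambda'+M\xi'\cdot T\lambda.
\end{equation}
Let $\Delta$ be the vector of signed maximal minors of $M$, whose last
entry is the determinant of the first $n$ columns. Thus $M\Delta=0$.

\begin{lemma}\label{frame}
Suppose that $M$ has rank $n$, and let $M^+$ be a right inverse. Then
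$x=W\Delta$ is non-zero and lies on $X$. The maps
\begin{align*}
\phi(y)&=y-UT^{-1}(M^+)^TW^TG_ty\qquad(y\in x^\perp),\\
\psi(y)&=y-WM^+(T^{-1})^TU^TG_ty\qquad(y\in x_0^\perp)
\end{align*}
induce mutually inverse isometries $\phi:V_x\to V_{x_0}$ and
$\psi:V_{x_0}\to V_x$, which do not depend on the choice of $M^+$.
\end{lemma}

\begin{proof}
Let $\Delta=(\lambda_0,\mu_0)$. We have $Q_t(x)=0$ by (\ref{fr1}). If
$x=0$ then (\ref{fr2}) gives $M\xi\cdot T\lambda_0=0$ for every $\xi$.
Hence $\lambda_0=0$, and then $\mu_0=0$, which is impossible.

If $y\in x^\perp$ then $W^TG_ty$ is orthogonal to the kernel of $M$.
There is therefore a unique $\lambda\in k(t)^n$ with
\[\la W\xi',y\ra_t=M\xi'\cdot T\lambda\quad\text{for all }\xi',\]
and $\phi(y)=y-U\lambda$. The choice $\xi'=(0,1)$ shows that
$\phi(y)\in x_0^\perp$, and the choice $\xi'=(\lambda,0)$ shows that
$Q_t(\phi(y))=Q_t(y)$. For $y=x$ we have $\lambda=\lambda_0$, whence
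$\phi(x)=\mu_0x_0$. Thus $\phi$ induces an isometry.

If $y\in x_0^\perp$ then $\psi(y)=y-W\xi$, where $\xi=(\lambda,\mu)$
satisfies $M\xi\cdot T\lambda'=\la W\xi',y\ra_t$ for all $\xi'$. By
(\ref{fr2}) we have $\la W\xi',\psi(y)\ra_t=-M\xi'\cdot T\lambda$. Hence
$\psi(y)\in x^\perp$ and $\phi(\psi(y))=y-\mu x_0$.
\end{proof}

We shall attach a frame to a point of the conic bundle in two ways.
Suppose first that $\ell_1,\dots,\ell_n$ are pairwise non-proportional
polynomials of degree at most 1, a constant being regarded as having its
root at infinity. Let $u_i\in k^5$ have zeroth coordinate zero, and
suppose that $Q_t(u_i)$ and $\la u_i,x_0\ra_t$ are multiples of $\ell_i$.
The \emph{split frame} has $U=(u_1,\dots,u_n)$ and
$T=\mathrm{diag}(\ell_1,\dots,\ell_n)$. Condition (\ref{fr1}) then holds
for exactly one matrix $M=(m_{ij})$, namely that given by
\begin{equation}\label{split}
Q_t(u_i)=m_{ii}\ell_i,\quad \la u_i,x_0\ra_t=m_{i,n+1}\ell_i,\quad
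\la u_i,u_j\ra_t=m_{ij}\ell_i+m_{ji}\ell_j\ \ (i\ne j).
\end{equation}
Let $q\in k[t]$ be separable of degree $n$, let $R=k[t]/(q)=k[\tau]$, and
let $u\in\mathcal C(R)$. We factor $q=\ell_1\cdots\ell_n$ over
$\overline k$, take the $u_i$ to be the values of $u$ at the roots, and
set
\[\Phi(u)=W\Delta/\disc(q).\]
This is independent of the factorization, and so lies in $k^5$. We have
\begin{equation}\label{scale}
\Phi(cu)=\Nm(c)^2\Phi(u)\qquad(c\in R).
\end{equation}
The isometries $\phi$ and $\psi$ are likewise defined over $k(t)$, and
they are unchanged when $u$ is multiplied by a unit of $R$.

The second frame shows that the division by $\disc(q)$ introduces no
denominators. Let $q$ be monic, but not necessarily separable. We allow
$k$ to be $\ZZ_p$, with $p$ odd. Identify $R$ with $k^n$ by means of the
basis $1,\tau,\dots,\tau^{n-1}$, and let $\res(\lambda)$ be the
coefficient of $\tau^{n-1}$ in $\lambda$. Represent $u\in\mathcal C(R)$
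by a polynomial vector of degree less than $n$, let $\delta$ be the
divided difference $(u(\sigma)-u(\tau))/(\sigma-\tau)$, and put
\[F(\sigma,\tau)=Q_\infty(u(\tau))-(\sigma-\tau)Q_\sigma(\delta)
\in k[\sigma,\tau]/(q(\sigma),q(\tau)).\]
We have $Q_t(u(\tau))=(t-\tau)Q_\infty(u(\tau))$ and
$(\sigma-\tau)Q_t=(t-\tau)Q_\sigma-(t-\sigma)Q_\tau$, whence
\[\la u(\sigma),u(\tau)\ra_t=(t-\tau)F(\sigma,\tau)+(t-\sigma)F(\tau,\sigma).\]
It follows that (\ref{fr1}) holds if $U\lambda=\res(\lambda u)$,
$T\lambda=(t-\tau)\lambda$ and
\[M\xi\cdot\eta=\res_\sigma\res_\tau
\big(\lambda(\sigma)\eta(\tau)F(\sigma,\tau)\big)
+\mu\res(\eta\la u,x_0\ra_\infty)\qquad(\eta\in R),\]
where $\la\ ,\,\ra_\infty$ is the polar form of $Q_\infty$. We call this
the \emph{power frame}. If $q$ is separable, with roots $\tau_i$, the
substitution $\lambda_i=\lambda(\tau_i)/q'(\tau_i)$ transforms it into
the split frame, by the uniqueness of $M$ in (\ref{split}). The square of
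the determinant of this substitution is $1/\disc(q)$. Hence the power
frame has $W\Delta=\Phi(u)$, and gives the same $\phi$ and $\psi$. We use
it to define $\Phi$ when $q$ is not separable.

By a \emph{parametrization} of $C_\tau$ over a ring $R$ we mean a map
$\nu:R^2\to\mathcal C(R)$ of the form
\[\nu(v',v'')=v'^2e_1+v'v''e_2+v''^2e_3,\]
where $e_1,e_2,e_3$ is a basis in which $C_\tau$ becomes
$d(y_2^2-y_1y_3)$, with $d\in R^\times$. We call $d$ the multiplier.

\begin{lemma}\label{codim}
Let $k$ be algebraically closed.

\noindent\textup{(i)} Let $q$ be monic and coprime to $f$, and let $\nu$
be a parametrization over $R=k[t]/(q)$. Then the set of $v\in R^2$ with
$\Phi(\nu(v))=0$ has codimension at least $2$.

\noindent\textup{(ii)} Let $\ell_1,\dots,\ell_n$ be as above, and let
$u_i$ be a general point on an irreducible curve in the fibre of $Y$ over
the root of $\ell_i$. Then the split frame has $W\Delta\ne0$.
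\end{lemma}

\begin{proof}
In (i) we may discard those $v$ which vanish at a root of $q$, since they
have codimension 2. In either case, suppose that $W\Delta=0$. By Lemma
\ref{frame} there is then an $\eta\ne0$ with $M\xi\cdot\eta=0$ for all
$\xi$. Put $z=UT^{-1}\eta$. By (\ref{fr1}) we have $Q_t(z+\mu x_0)=0$ for
all $\mu$.

For the split frame $z=\sum\eta_iu_i/\ell_i$, and we let $q_1$ be the
product of those $\ell_i$ for which $\eta_i\ne0$. For the power frame $z$
is the representative of $\eta u$ of degree less than $n$, divided by
$q$. Here we write $\eta=(q/q_1)\eta_1$, with $q_1\mid q$ and $\eta_1$ a
unit modulo $q_1$. Let $e\ge1$ be the degree of $q_1$ as a binary form.
In both cases $q_1z$ is a vector of binary forms of degree $e-1$, which
agrees with a unit multiple of $u$ modulo $q_1$. It therefore defines a
section $\Gamma\subset Y$ of the conic bundle, of degree at most $e-1$ in
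$\PP^3$, which agrees with $u$ modulo $q_1$.

A smooth rational curve $\Gamma$ of degree $j\ge1$ on a smooth cubic
surface has $\Gamma^2=j-2$, so that
$\dim|\Gamma|\le h^0(\mathcal O_{\PP^1}(j-2))=j-1$. There are finitely
many classes of such curves for each $j$. Thus our sections lie in
finitely many families of dimension at most $e-2$, and there are none if
$e=1$. On the other hand the reduction of $u$ modulo $q_1$, taken up to
units, ranges over a variety of dimension $e$. In case (i) this is
$\PP^1(k[t]/(q_1))$, and the map to it from the remaining vectors $v$ has
fibres of constant dimension. There are finitely many $q_1$, and so both
assertions follow.
\end{proof}

\section{Proof of Theorem \ref{th3}: the lattices}\label{s3}

We begin with some choices which do not depend on $B$. Consider the
tangent vectors $u(\zeta)=(0,1,\zeta,0,0)$ at $x_0$. As $x_0$ lies on no
line, the rational function $-Q_0(u(\zeta))/Q_\infty(u(\zeta))$ has
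degree 2. Choose $\zeta_1,\dots,\zeta_n\in\QQ$ at which it takes distinct
finite values $t_i$, with $f(t_i)\ne0$, and such that the other preimage
$\zeta_i^*$ of $t_i$ is finite and different from $\zeta_i$. After
multiplying $Q_0$ by an integer, and rescaling so as to restore
(\ref{shape}), we may suppose that $t_i\in\ZZ$. Put $q_*=\prod(t-t_i)$.

The polynomial $Q_{t_j}(u(\zeta))$ is a non-zero multiple of
$(\zeta-\zeta_j)(\zeta-\zeta_j^*)$. For the split frame with
$\ell_i=t-t_i$ and $u_i=u(\zeta_i)$ we therefore find from (\ref{split})
that
\[m_{i,n+1}=0,\qquad
m_{ij}=Q_\infty(u_i)\frac{\zeta_j-\zeta_j^*}{\zeta_i-\zeta_j^*}
\quad(1\le i,j\le n).\]
Cauchy's determinant formula shows that $\det(m_{ij})_{i,j\le n}\ne0$.
Thus $M$ has rank $n$, and the point given by this frame is $x_0$.

Let $S$ be a finite set of primes such that $\Omega$ contains a
neighbourhood of $x_0$ of the form
$\prod_{w\in S\cup\{\infty\}}\Omega_w\times\prod_{p\notin S}X(\QQ_p)$. We
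include in $S$ the primes of bad reduction of $X$ and $Y$, the primes
dividing the leading coefficient or the discriminant of $q_*f$, and all
primes up to a constant $p_0(n)>n$ to be chosen in \S\ref{s4}.

Let $w\in S\cup\{\infty\}$. For $\tau\in\QQ_w$ near $t_i$ the implicit
function theorem provides a parametrization $\nu_{i,\tau}$ of $C_\tau$
over $\QQ_w$, continuous in $\tau$, with $\nu_{i,t_i}(1,0)=u(\zeta_i)$.
We shall say that $\tau_i\in\QQ_w$ and $v^{(i)}\in\QQ_w^2$, for
$1\le i\le n$, are \emph{close} if they lie in fixed small compact
neighbourhoods of $t_i$ and $(1,0)$. These are chosen so that the split
frame with $\ell_i=t-\tau_i$ and $u_i=\nu_{i,\tau_i}(v^{(i)})$ always has
$\det(m_{ij})_{i,j\le n}\ne0$, and gives a point in $\Omega_w$. By
compactness $M$ is bounded, and $M^+$ may be taken to be bounded. We fix
an integer $m$, whose prime factors are the elements of $S$, with the
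following property for each $p\in S$. Any polynomial of degree $n$
congruent to $q_*$ modulo $m$ has $n$ roots in $\ZZ_p$, and these are
close, as are all vectors congruent to $(1,0)$ modulo $m$.

From now on implied constants may depend on $n$ and on these choices, but
on nothing else. The letter $A$ always denotes an \emph{absolute}
constant, not necessarily the same at each occurrence.

Let $P\equiv1\pmod m$ be a large prime which splits completely in the
field of definition of the lines on $Y$. We consider the polynomials
\[q=Pq_*+mfr,\]
where $r\in\ZZ[t]$ has degree $n-6$ and coefficients in $[1,cP]$. Here
$c$ is a positive constant, so small that the roots $\tau_i$ of $q$ are
real and close. Each $q$ has degree $n$ and leading coefficient $P$.

\begin{lemma}\label{family}
Put $L=(\log P)^2$. There are $\gg P^{n-5}$ of these polynomials such that
\begin{itemize}
\item[(i)] $fr$ is separable of degree $n-1$ modulo $P$;
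\item[(ii)] $q$ is irreducible; and
\item[(iii)] $q$ has a simple root modulo $p$ for $\gg L/\log L$ primes
$p\in[L,2L]$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition (i) fails for $O(P^{n-6})$ choices of $r$. If $q$ is reducible
it has a monic integer factor, as $P$ is prime. For small $c$ this factor
must be a product of some of the $t-t_i$. Then $r(t_i)=0$ for some $i$,
which again excludes $O(P^{n-6})$ choices. Now let $p\in[L,2L]$, and let
$s\in\FF_p$ with $f(s)\ne0$. As $r$ varies the pair $(q(s),q'(s))$ is
asymptotically equidistributed in $\FF_p^2$. The mean number of simple
roots is therefore at least $1/2$, so that a proportion at least $1/(2n)$
of the polynomials have one. It follows that a proportion at least
$1/(4n)$ have a simple root for at least a proportion $1/(4n)$ of the
primes.
\end{proof}

Fix such a $q$, and let $K=\QQ(\tau)$ be the corresponding field. For a
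place $w$ of $\QQ$ we write $K_w=K\otimes\QQ_w$. Thus $K_w=\QQ_w^n$ for
$w\in S\cup\{\infty\}$. Let $R$ be the order in $K$ whose completion
$R_p$ is $\ZZ_p[\tau]$ for $p\notin S\cup\{P\}$, and is maximal for
$p\in S\cup\{P\}$. By (i), the binary form $q$ has $n$ distinct roots
modulo $P$. Hence $P$ is unramified in $K$, and the discriminant $D$ of
$R$ satisfies
\[D\asymp\disc(q)\asymp P^{2n-2}.\]
Six primes $\fp\mid P$ of degree one will be called \emph{special}. At
one of them $\tau$ has a simple pole, and at the other five $\tau$ reduces
to a root of $f$. At each of these five $f(\tau)$ is a uniformizer, since
$mf(\tau)r(\tau)=-Pq_*(\tau)$.

We now choose a parametrization $\nu_w$ of $C_\tau$ over each $K_w$, with
multiplier $d_w$. For $w\in S\cup\{\infty\}$ we use the maps
$\nu_{i,\tau_i}$. If $p\notin S\cup\{P\}$ then $f(\tau)\in R_p^\times$,
because $q_*$ and $f$ are coprime modulo $p$. Thus $C_\tau$ is unimodular,
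and we take a parametrization over $R_p$. We do the same at the
non-special primes above $P$. At the pole of $\tau$ we do the same for the
form $\tau^{-1}Q_\tau$, which is unimodular on the lattice of integral
vectors $(0,y_1,y_2,y_3,\tau y_3)$. Here $|d_P|_\fp=P$. At the other
special primes $C_\tau$ reduces to a pair of rational lines, by our choice
of $P$. It is therefore integrally equivalent to $y_1y_2-\pi y_3^2$ with
$\pi$ a uniformizer, and in these coordinates we take
$\nu_P(v',v'')=(\pi v'^2,v''^2,v'v'')$. Here $|d_P|_\fp=P^{-1}$. Notice
that $\nu_p$ has integral coefficients for every $p\notin S$, and that
\begin{equation}\label{dw}
\prod_w|\Nm d_w|_w\asymp P^{-4}.
\end{equation}

By the Hasse principle for conics there is a parametrization $\nu$ over
$K$, with multiplier $d$ say. We may take $\nu_p=\nu$ for almost all $p$.
Since a similitude of a ternary space is a scalar times a rotation, and
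$\mathrm{SO}_3=\mathrm{PGL}_2$, we have
\[\nu=c_w\,\nu_w\circ g_w,\qquad d=c_w^2(\det g_w)^2d_w,\]
with $c_w\in K_w^\times$ and $g_w\in\mathrm{GL}_2(K_w)$, both being
trivial for almost all $w$. We rescale $g_\infty$ and $c_\infty$ so that
$\prod_w|\Nm\det g_w|_w=D^{-1}$. The product formula and (\ref{dw}) then
give
\begin{equation}\label{cw}
\prod_w|\Nm c_w|_w\asymp DP^2\asymp P^{2n}.
\end{equation}

Let $a=(a_w)$ be an idele of $K$ of norm 1. For $v\in K^2$ we put
$v_w=a_w^{-1}g_wv$, so that
\begin{equation}\label{local}
\nu(v)=c_wa_w^2\,\nu_w(v_w).
\end{equation}
We write $v_\infty=(v^{(1)},\dots,v^{(n)})\in(\RR^2)^n$, and define
\[\Lambda_a=\{v\in K^2:\,v_p\in R_p^2\text{ for all }p\},\]
equipped with the Euclidean length $|v_\infty|$. This is a lattice of rank
$2n$ and covolume 1. Up to isometry it depends only on the class of $a$ in
the compact group
\[\mathcal G=K^\times\backslash\Ad_K^1/\textstyle\prod_pR_p^\times.\]
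We normalize Haar measure on $\Ad_K^1$ by giving measure 1 to the set
where $a_p\in R_p^\times$ for all $p$ and the real components lie in
$[1/2,2]$. If $\mathcal O$ is the maximal order, the volume of $\mathcal G$
is then of order
$h_K\mathrm{Reg}_K\prod_p[\mathcal O_p^\times:R_p^\times]$, and we have
$[\mathcal O_p^\times:R_p^\times]\ge(1-1/p)^n[\mathcal O_p:R_p]$. The
Brauer--Siegel theorem \cite{Br} states that
$h_K\mathrm{Reg}_K\gg_{n,\ep}|\disc K|^{1/2-\ep}$ for fields of degree
$n$. Hence
\begin{equation}\label{mass}
\mathrm{vol}(\mathcal G)\gg P^{n-2}.
\end{equation}

\begin{lemma}\label{lines}
Every non-zero $v\in\Lambda_a$ has length $\gg P^{-1}$, and the lattice
$\Lambda_a\cap Kv$ has covolume $\gg P^{-1}$.
\end{lemma}

\begin{proof}
For each $p$ there is an $R_p$-linear combination $j_p$ of the two
coordinates of $v_p$ which generates the same ideal of $\mathcal O_p$ as
they do. This is clear if $R_p$ is maximal. Otherwise $p>n$, and we may
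take the first coordinate plus a suitable integer multiple of the second.
Put
\[h=\prod_p|\Nm j_p|_p\prod_{i\le n}|v^{(i)}|.\]
The projective point $\nu(v)$ has height at least 1 relative to $K$. By
(\ref{cw}) and (\ref{local}) this height is $O(P^{2n}h^2)$, so that
$h\gg P^{-n}$. The first claim follows, since $h\le|v_\infty|^n$. If
$bv\in\Lambda_a$ with $b\in K$, then $bj_p\in R_p$ for all $p$. The
covolume of $\Lambda_a\cap Kv$ is therefore at least $D^{1/2}h\gg P^{-1}$.
\end{proof}

We call $a$ \emph{balanced} if all the successive minima of $\Lambda_a$
lie between $P^{-2/n}$ and $P^{2/n}$.

\begin{lemma}\label{round}
If $P$ is large, the balanced classes make up at least half the volume of
$\mathcal G$.
\end{lemma}

\begin{proof}
Let $s_1\le\dots\le s_{2n}$ be the logarithms of the successive minima of
$\Lambda_a$. Minkowski's second theorem gives $\sum s_i=O(1)$, and then
Lemma \ref{lines} gives $s_i=O(\log P)$. Put $\gamma_j=s_{j+1}-s_j$. When
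$\gamma_j>0$ let $E_j$ be the $\QQ$-span of vectors attaining the first
$j$ minima. Let $\Gamma(a)$ be the sum of the $\gamma_j$, with $\gamma_n$
omitted if it is positive and $E_n$ is a $K$-line. We shall show that
$\Gamma(a)$ is small on average by considering the continuous function
$\Psi(a)=\sum s_i^2$.

Lemma \ref{family} provides a set $\mathcal P$ of $\gg L/\log L$ invertible
prime ideals $\fp$ of $R$, with distinct prime norms $p\in[L,2L]$. Let
$\pi_\fp$ be the idele which is $p$ at $\fp$, is $p^{1/n}$ at the real
places, and is 1 elsewhere. Then $\Lambda_{a\pi_\fp}$ is $\fp\Lambda_a$,
with lengths divided by $p^{1/n}$. As
$p\Lambda_a\subseteq\fp\Lambda_a\subseteq\Lambda_a$, each $s_i$ changes by
an amount $\delta_i$ with $|\delta_i|\le\log p$. Put
$\sigma_j=\delta_1+\dots+\delta_j$, so that $\sigma_{2n}=O(1)$. Partial
summation gives
\begin{equation}\label{drift}
\Psi(a\pi_\fp)-\Psi(a)=-2\sum_{j<2n}\gamma_j\sigma_j+O(\log P).
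\end{equation}

Suppose that $\gamma_j>2\log L$. Then $E_j$ is also spanned by vectors
attaining the first $j$ minima of $\Lambda_{a\pi_\fp}$. Minkowski's second
theorem, applied in $E_j$, shows that
\[\sigma_j=(e_\fp-j/n)\log p+O(1),\]
where $e_\fp$ is the dimension of the image of $\Lambda_a\cap E_j$ in
$\Lambda_a/\fp\Lambda_a\cong\FF_p^2$. Let $e\in\{1,2\}$ be the dimension of
the $K$-span of $E_j$. Among the vectors attaining the minima we can find
two, $v$ and $y$, which are independent over $K$, and such that $e$ of
them lie in $E_j$. We have $e_\fp\ge e$ unless $\fp$ divides
$\det(v_p,y_p)$. By the product formula
\[\prod_p|\Nm\det(v_p,y_p)|_p^{-1}
=D\prod_{i\le n}|\det(v^{(i)},y^{(i)})|\le P^{O(1)},\]
so that there are only $O(\log P)$ such exceptional primes. The mean of
$\sigma_j$ over $\fp\in\mathcal P$ is therefore at least
$(e-j/n)\log L-O(1)$. Now $j\le en$, with equality only when $j=n$ and
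$E_n$ is a $K$-line. In that case the mean is at least $-O(1)$, and
otherwise it is at least $(\log L)/(2n)$.

Gaps with $\gamma_j\le2\log L$ contribute $O((\log L)^2)$ to
(\ref{drift}). We conclude that
\[\frac1{\#\mathcal P}\sum_{\fp\in\mathcal P}
\big(\Psi(a\pi_\fp)-\Psi(a)\big)\le-\frac{\log L}{n}\Gamma(a)+O(\log P).\]
The left-hand side integrates to zero over $\mathcal G$. Hence
$\Gamma(a)\ll(\log P)/\log L=o(\log P)$ on at least half of $\mathcal G$.
For such $a$, if no gap was omitted then all the $s_i$ are $o(\log P)$. If
$\gamma_n$ was omitted then $s_n-s_1$ and $s_{2n}-s_{n+1}$ are
$o(\log P)$, while Lemma \ref{lines} gives
$s_1+\dots+s_n\ge-\log P-O(1)$. In either case
$|s_i|\le(1/n+o(1))\log P$ for every $i$.
\end{proof}

\section{Proof of Theorem \ref{th3}: points of small height}\label{s4}

We shall need the following form of Ekedahl's sieve.

\begin{lemma}\label{sieve}
Let $F_1,\dots,F_s\in\ZZ[k_1,\dots,k_d]$ have degree at most $e$ and
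coefficients of modulus at most $E\ge2$. Let $\mathcal S$ be a set of
primes exceeding $p_0$. Suppose that the common zeros of the $F_i$ have
codimension at least $2$ over $\overline\QQ$, and over $\overline\FF_p$
for every $p\in\mathcal S$. Then for any integer $J\ge2$ the number of
$k\in\{1,\dots,J\}^d$ for which some $p\in\mathcal S$ divides every
$F_i(k)$ is
\[O_{d,e,s}\big(J^dp_0^{-1}+J^{d-1}\log(EJ)\big).\]
\end{lemma}

\begin{proof}
A prime $p\le J$ contributes $O(J^dp^{-2})$, and these terms give the
first part of the bound. We show by induction on $d$ that the primes $p>J$
contribute $O(J^{d-1}\log(EJ))$. If $d=1$ there are no common zeros. For
$d\ge2$ write $k=(k',k_d)$. The coefficients of the $F_i$, regarded as
polynomials in $k_d$, satisfy the hypotheses in $d-1$ variables. This
disposes of the case in which $p$ divides all these coefficients. The
points $k'$ for which the polynomials $F_i(k',\cdot)$ have a common
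complex root lie on a hypersurface of bounded degree, and contribute
$O(J^{d-1})$. For any other $k'$, Cramer's rule shows that the ideal they
generate in $\ZZ[k_d]$ contains a non-zero integer of size $(EJ)^{O(1)}$.
This leaves $O(\log(EJ))$ primes $p$, each allowing $O(1)$ values of
$k_d$.
\end{proof}

\begin{lemma}\label{vector}
If $a$ is balanced and $P$ is large, there is a vector $v\in\Lambda_a$
such that
\begin{itemize}
\item[(i)] $v_p\equiv(1,0)\pmod m$ for $p\in S$, and
$v^{(i)}=P^{4/n}\big((1,0)+O(P^{-1/n})\big)$ for $i\le n$; and
\item[(ii)] $\Phi(\nu_p(v_p))$ is integral and non-zero modulo $p$, for
every $p\notin S$.
\end{itemize}
Moreover the coordinates of $v_p$ generate the unit ideal of $R_p$ for
every $p$, and the point $x=\Phi(\nu(v))$ lies in $X(\QQ)\cap\Omega$ and
has $H(x)\ll P^{2n+17}$.
\end{lemma}

\begin{proof}
The lattice $\Lambda_a$ has a basis $b_1,\dots,b_{2n}$ of vectors of
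length $O(P^{2/n})$. We may therefore choose $v^*\in\Lambda_a$ satisfying
(i). If $J=\lfloor P^{1/n}\rfloor$ then (i) holds for all the vectors
\[v(k)=v^*+m(k_1b_1+\dots+k_{2n}b_{2n}),\qquad k\in\{1,\dots,J\}^{2n}.\]
For $p\notin S$ the map $k\mapsto v(k)_p$ extends to an affine isomorphism
$\ZZ_p^{2n}\to R_p^2$.

Choose $\kappa\in\QQ^\times$ with $|\kappa|_p=|\Nm(c_pa_p^2)|_p^{-2}$ for
every $p$. By (\ref{scale}) and (\ref{local}), the polynomial vector
$\kappa\Phi(\nu(v(k)))$ is, at each $p$, a unit multiple of
$\Phi(\nu_p(v(k)_p))$. For $p\notin S\cup\{P\}$ the latter has integral
coefficients, by the power frame for $q/P$. For $p=P$ we use the split
frame over an unramified extension of $\ZZ_P$. The factors $\ell_i$ may be
taken to be primitive, and they are pairwise non-proportional modulo $P$,
so that (\ref{split}) again shows integrality. For $p\in S$ the
denominators are bounded. There is thus a fixed power $m_1$ of $m$ such
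that
\[\mathbf F(k)=m_1\kappa\,\Phi(\nu(v(k)))\]
is a vector of five polynomials over $\ZZ$, of degree at most $4n$.

At the real place we use the split frame with $\ell_1=P(t-\tau_1)$ and
$\ell_i=t-\tau_i$ for $i>1$. This gives
\[|\Phi(\nu_\infty(v_\infty))|\ll P^{-1}\disc(q)^{-1}
\prod_{i\le n}|v^{(i)}|^4.\]
Since $a$ has norm 1, we deduce from (\ref{cw}) that
\begin{equation}\label{ht}
|\mathbf F(k)|\ll P^{4n}\cdot P^{1-2n}\cdot P^{16}=P^{2n+17}
\end{equation}
throughout our box. In the same way the coefficients of $\mathbf F$ are
$P^{O(1)}$.

By Lemma \ref{codim}(i) the zeros of $\mathbf F$ have codimension at least
2, both in characteristic zero and modulo each $p\notin S\cup\{P\}$. We
choose $p_0(n)$ so large that the first term in Lemma \ref{sieve} is at
most $J^{2n}/2$. The second term is $o(J^{2n})$. At each geometric point
above $P$, the reduction of $\nu_P$ parametrizes a curve in the
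corresponding fibre of $Y$. Lemma \ref{codim}(ii) therefore shows that
$\mathbf F$ does not vanish identically modulo $P$, so that
$P\mid\mathbf F(k)$ for only $O(J^{2n-1})$ points of the box. Hence some
$v=v(k)$ satisfies (ii).

By (i) our data are close at each $w\in S\cup\{\infty\}$, after a
rescaling at the real place. Hence $x\in\Omega$, and (\ref{ht}) bounds its
height. Finally let $p\notin S$. As $R_p/pR_p$ is a principal ideal ring
we may write $v_p\equiv by\pmod p$ with $y\in R_p^2$, where $b$ generates
the same ideal modulo $p$ as the coordinates of $v_p$. Then
$\Phi(\nu_p(v_p))\equiv\Nm(b)^4\Phi(\nu_p(y))$, so that $b$ is a unit by
(ii). For $p\in S$ the corresponding claim follows from (i).
\end{proof}

We call a pair $(q,[u])$ \emph{admissible} if $q$ is as in Lemma
\ref{family}, and $[u]$ is the projective point of a vector $u=\nu(v)$
given by Lemma \ref{vector} for some balanced $a$. Suppose that $a$ and
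$\tilde a$ lead to the same pair. On multiplying $\tilde a$ by an element
of $K^\times$ we may assume that they lead to the same vector $v$. The
primitivity of $v$ then shows that $\tilde a_p/a_p\in R_p^\times$ for all
$p$, and (i) shows that the real components of $\tilde a/a$ have order 1.
The classes leading to a given pair therefore lie in a set of volume
$O(1)$. By (\ref{mass}) and Lemmas \ref{family} and \ref{round},
\begin{equation}\label{pairs}
\#\{\text{admissible pairs}\}\gg P^{n-5}\cdot P^{n-2}=P^{2n-7}.
\end{equation}

\section{Proof of Theorem \ref{th3}: multiplicities}\label{s5}

It remains to establish the following bound.

\begin{lemma}\label{mult}
Any point $x\in X(\QQ)$ arises from $O(P^A)$ admissible pairs.
\end{lemma}

Fix one pair $(q,[u])$ giving $x$, together with its idele $a$, its vector
$v$, and its isometries $\phi$ and $\psi$. Let $(\tilde q,[\tilde u])$ be
any admissible pair giving $x$, with isometry
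$\tilde\phi:V_x\to V_{x_0}$. Then
\[\rho=\pm\tilde\phi\psi\]
is a rotation of $C_t$ over $\QQ(t)$, for a suitable sign. We shall show
that $\rho$ determines $(\tilde q,[\tilde u])$, and then count the
possibilities for $\rho$ by using the lattice dual to $\Lambda_a$.

We regard $\rho$ as a $3\times3$ matrix, and claim that for a fixed power
$m_2$ of $m$,
\begin{equation}\label{rho}
m_2q\tilde q\rho\ \text{ has entries in $\ZZ[t]$, of degree $\le2n+1$,
with coefficients $O(P^2)$.}
\end{equation}
Indeed at each place we may compute $\psi$ and $\tilde\phi$ from
whichever frames we please. For $p\notin S$ we take the integral frames
used in proving Lemma \ref{vector}. By part (ii) of that lemma their
matrices $M$ have rank $n$ modulo $p$, and so have integral right
inverses. Moreover $qT^{-1}$ is integral, and similarly for $\tilde q$.
The formulae in Lemma \ref{frame} then show that $q\tilde q\rho$ is a
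$p$-integral polynomial matrix. For $w\in S\cup\{\infty\}$ we take the
split frames of the close data, for which $U$, $M$ and $M^+$ are bounded.
This bounds the denominators at primes of $S$, and shows that $\rho$ is
bounded on a fixed large circle in the complex $t$-plane. It also shows
that $\rho(t)=O(|t|)$ as $t\to\infty$, the factor $t$ coming from the
substitution $y_4=ty_3$. This proves (\ref{rho}).

We next examine the poles, using the split frame over $\overline\QQ$ with
$\ell_i=t-\tau_i$. Let $\mathbf e_i$ be the standard basis vectors, and
put $z_i=WM^+\mathbf e_i$. Then
\[\phi(y)=y-\sum_i\frac{\la z_i,y\ra_t}{t-\tau_i}u_i,\qquad
\psi(y)=y-\sum_i\frac{\la u_i,y\ra_t}{t-\tau_i}z_i.\]
No $z_i$ is a multiple of $x$. For otherwise there would be a vector
$\xi=(\lambda,\mu)$ with $W\xi=0$ and $M\xi=\mathbf e_i$. Then
(\ref{fr1}) would give $\lambda_i=0$. Taking $M\xi'=\mathbf e_j$ in
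(\ref{fr2}) would give $\ell_i\lambda_i'+\ell_j\lambda_j=0$, and so
$\lambda_j=0$ for $j\ne i$. Hence $\lambda=0$ and $\mu=0$, a contradiction.

We measure poles with respect to the lattices in $V_x$ and $V_{x_0}$
formed by the images of regular vectors. These lattices are unimodular at
$\tau_i$, since $f(\tau_i)\ne0$. The formulae above now show that the
finite poles of $\phi$ and $\psi$ are precisely the points $\tau_i$, and
are simple. The residue of $\phi$ at $\tau_i$ has image spanned by $u_i$,
and the residue of $\psi$ has kernel $u_i^\perp$. The same applies to the
second pair. In particular $\tilde\phi=\pm\rho\phi$ determines $\tilde q$
and $[\tilde u]$, as required.

Let $\mathcal A$ be the even Clifford algebra of $C_t$ over $\ZZ[t]$,
with its standard basis of four elements. The rotation $\rho$ is
conjugation by some $\alpha\in\mathcal A$, whose coordinates
$\alpha_j\in\ZZ[t]$ we may take to have no common factor. The map
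$\alpha\mapsto(\nrd\alpha,\ y\mapsto\alpha y\overline\alpha)$ induces a
linear isomorphism between the ten-dimensional spaces
$\mathrm{Sym}^2\mathcal A$ and $\QQ(t)\oplus\mathrm{End}(V_{x_0})$ over
$\QQ(t)$, as one sees after splitting $\mathcal A$. Its matrix depends
only on $C_t$, and has entries of degree at most $A$. Thus the quotients
$\alpha_j\alpha_k/\nrd\alpha$ are fixed linear combinations of 1 and the
entries of $\rho$. By (\ref{rho}) there is therefore a fixed non-zero
$f_1\in\ZZ[t]$ such that the expressions
\[f_1q\tilde q\,\alpha_j\alpha_k/\nrd\alpha\]
all lie in $\ZZ[t]$, and have degree at most $2n+A$ and coefficients
$O(P^2)$. As the $\alpha_j$ are coprime, $f_1q\tilde q/\nrd\alpha$ itself
lies in $\ZZ[t]$. By the multiplicativity of Mahler measure we conclude
that
\begin{equation}\label{alpha}
\text{each $\alpha_j$ has degree at most $n+A$, and coefficients $O(P)$.}
\end{equation}

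The parametrization $\nu$ identifies $\mathcal A\otimes_{\ZZ[t]}K$ with
$M_2(K)$. We claim that $\alpha(\tau)v=0$, apart from $O(1)$ rotations
$\rho$. To see this we work over $\overline\QQ[[t-\tau_1]]$, and identify
both unimodular lattices with the matrices of trace zero, in such a way
that $u_1$ reduces to a nilpotent matrix annihilating the corresponding
conjugate of $v$. Up to sign, any isometry is conjugation by a primitive
$2\times2$ matrix $\beta$, and the order of its pole is the order of
vanishing of $\det\beta$. If this is positive, the kernel of the leading
polar coefficient consists of those matrices which preserve the line
$\ker\beta(\tau_1)$. Thus $\psi$ is given by a matrix $\beta$ for which
$\det\beta$ has a simple zero and $\beta(\tau_1)v=0$. Similarly
$\tilde\phi$ is given by a matrix $\tilde\beta$ whose determinant has at
most a simple zero.

If $\tilde\beta\beta$ is primitive then it is a unit multiple of $\alpha$,
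and we obtain $\alpha(\tau)v=0$. If it is not, then $\det\tilde\beta$
vanishes at $\tau_1$, so that $\tilde q=q$. Moreover $\tilde\beta\beta$ is
then $t-\tau_1$ times an invertible matrix. Hence $\rho$ is regular at
$\tau_1$, and so at every root of $q$. By (\ref{rho}) and Gauss's lemma
$m_2\rho$ then has entries in $\ZZ[t]$, of degree at most 1 and with
bounded coefficients. This proves the claim.

We now count the elements $\alpha$ satisfying (\ref{alpha}) and
$\alpha(\tau)v=0$. For each of them there is a unique $z\in K^2$ such that
\[\alpha(\tau)y=\det(v,y)\,q'(\tau)z\qquad(y\in K^2).\]
Put $z_w^*=a_w(\det g_w)^{-1}g_wz$. Then $\det(z,y)=\det(z_w^*,y_w)$, and
the matrix of $\alpha(\tau)$ relative to $\nu_w$ is
\[g_w\alpha(\tau)g_w^{-1}:\ y_w\longmapsto\det(v_w,y_w)\,q'(\tau)z_w^*.\]
Let $\Lambda_a^*$ be the lattice dual to $\Lambda_a$ under the pairing
$\Tr_{K/\QQ}\det(z,y)$. Using the primitivity of $v_p$, we examine $z$ one
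place at a time.

If $p\notin S\cup\{P\}$ the matrix above has entries in $R_p$, so that
$q'(\tau)z_p^*\in R_p^2$. Since $q'(\tau)^{-1}R_p$ is the trace dual of
$R_p$, the vector $z$ lies in $\Lambda_a^*$ locally at $p$. For $p\in S$
the denominator of $z_p^*$ is bounded. At a non-special prime above $P$
the matrix is integral and $q'(\tau)$ is a unit, so that $z_P^*$ is
integral there. At a special prime $\fp$ the entries of the matrix are at
most $P^A\max_j|\alpha_j(\tau)|_\fp$. At five of these primes $\tau$ is
integral and $q'(\tau)$ is a unit. At the pole of $\tau$ we have
$|\alpha_j(\tau)|_\fp\le P^{n+A}$ by (\ref{alpha}), while
$|q'(\tau)|_\fp=P^{n-2}$. Thus $|z_P^*|_\fp\le P^A$ at all six. It follows
that $z$ lies in a lattice, independent of $\alpha$, which contains
$\Lambda_a^*$ with index $O(P^A)$.

At the real embeddings we have $\alpha_j(\tau_i)\ll P$,
$|q'(\tau_i)|\asymp P$ and $|v^{(i)}|\asymp P^{4/n}$. Hence
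$|z_\infty^*|\ll P^{-4/n}$. Suppose that two of our vectors $z$ lie in the
same coset of $\Lambda_a^*$. Their difference pairs with any vector of
$\Lambda_a$ of length at most $P^{2/n}$ to give an integer of size
$O(P^{-2/n})$, which must vanish when $P$ is large. Since $a$ is balanced
such vectors span $K^2$ over $\QQ$, and so the two vectors $z$ are equal.
There are therefore $O(P^A)$ possibilities for $z$.

Finally, $z$ determines $\alpha$ modulo $q$. The polynomial $q$ is
primitive and has Mahler measure of order $P$. By (\ref{alpha}), two
elements $\alpha$ with the same $z$ therefore differ by $q$ times an
element whose coordinates are integer polynomials of degree at most $A$,
with bounded coefficients. Hence there are $O(P^A)$ possibilities for
$\alpha$, and so for $\rho$. This completes the proof of Lemma \ref{mult}.

\bigskip

Combining (\ref{pairs}) with Lemmas \ref{vector} and \ref{mult}, we obtain
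$\gg P^{2n-A}$ distinct points of $X(\QQ)\cap\Omega$, each of height
$O(P^{2n+17})$. If $B$ is large, the Chebotarev density theorem lets us
choose our prime $P$ so that $P^{2n+17}\asymp B$ and all these heights are
at most $B$. The number of points is then
\[\gg B^{(2n-A)/(2n+17)}\ge B^{1-(A+17)/(2n)}.\]
This proves Theorem \ref{th3}, and with it Theorems \ref{th1} and
\ref{th2}.

\end{document}
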